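# From a level set law to logarithmic fluctuations for competitive erosion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider competitive erosion, a model in which two internal DLA clusters, one blue and one red, grow at each other's expense on a finite graph. On a planar cylinder of size $n$, the two colors are known to separate at stationarity along an interface of width $o(n)$. We prove that the width is $O(\log n)$ in every dimension $d\ge2$, and that in dimension 2 the inner and outer errors are both of exact order $\log n$. On an arbitrary graph with arbitrary sources, we show that the blue set follows a level set of the voltage, with an error bounded by the largest effective resistance. As a consequence, in a smooth planar domain with two point sources on the boundary, the colors are separated by a hyperbolic geodesic, with no exceptional site away from it. The proofs use an energy identity, a linearization on an intermediate scale, and a singular integral estimate.

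## 1. Introduction

Competitive erosion is a Markov chain on the two-colorings of a finite connected graph with vertex set $V$. We are given two probability measures $\mu_B,\mu_R$ on $V$, called the sources, and an integer $0<k<|V|$. A configuration is a set $A\subset V$ with $|A|=k$. Its sites are blue, and all other sites are red.

A *round* has two steps. A blue explorer starts with law $\mu_B$ and follows a simple random walk up to the first site $X\notin A$, possibly its starting point. This site turns blue. An independent red explorer then starts with law $\mu_R$ and walks up to the first site $Y\in A\cup\{X\}$, which turns red. The new configuration is
$$A'=(A\cup\{X\})\setminus\{Y\}.$$
Throughout, $\pi$ denotes any stationary law of this chain.

Without the red explorers, the blue set grows by internal diffusion limited aggregation (internal DLA). Meakin and Deutch [MD] introduced that model to ask how smooth a surface shaped by diffusion can be. On $\mathbb Z^d$ the cluster is asymptotically a ball [LBG], and Lawler [La] bounded its fluctuations at radius $n$ by $n^{1/3}$, up to logarithms. Asselah and Gaudillière [AG1, AG2] and Jerison, Levine and Sheffield [JLS1, JLS2] reduced this to a power of $\log n$. The best of their bounds are $\log n$ for $d=2$ and $\sqrt{\log n}$ for $d\ge3$. The lower bound $\sqrt{\log n}$ of [AG3] matches the second and leaves a gap in the plane. For cylinders, see [JLS3, BSY].

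Competitive erosion, which was proposed by Propp, raises the same question for a surface that grows and dissolves at the same time. It was studied in [GLPP, GP], and a variant on $\mathbb Z$ in [GLS].

The basic example is the cylinder. Let $d\ge2$, $\mathbb T=(\mathbb Z/n\mathbb Z)^{d-1}$ and $N=n^{d-1}$. Fix $\kappa>0$ and assume $\kappa n^d\le k\le(1-\kappa)n^d$. With $H=\lfloor k/N\rfloor$, let
$$V=\mathbb T\times\{1-H,\dots,n-H\}.$$
The blue source is uniform on the bottom level, and the red source is uniform on the top level. A flat interface sits at height about 0. The inner and outer errors are
$$\delta_I=\max\{1-y:(x,y)\notin A\},\qquad \delta_O=\max\{y:(x,y)\in A\}.$$
The height of column $x$ is $h(x)=|\{y:(x,y)\in A\}|-H$, so that $-\delta_I\le h\le\delta_O$. The main result of [GLPP] gives the following.

**Theorem 1.1 (Ganguly, Levine, Peres and Propp).** *Assume $d=2$ and $k/n^2\to\alpha\in(0,1)$. For every $\varepsilon>0$, $\pi(\delta_I\vee\delta_O>\varepsilon n)\to0$.*

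We know of no bound better than $o(n)$. Our main result identifies the order of the errors in the plane.

**Theorem 1.2.** *Assume $d\ge2$. For every $p>0$ there is $C_p$ such that, for $n$ large,*
$$\pi\big(\delta_I\vee\delta_O> C_p\log n\big)\le n^{-p}.\tag{1.1}$$
*If $d=2$, there are $c,C>0$ such that*
$$\lim_{n\to\infty}\pi\big(\delta_I\wedge\delta_O\ge c\log n\big)=1\tag{1.2}$$
*and, for $n$ large,*
$$c\log n\le E_\pi\Big[\frac1N\sum_{x}h(x)^2\Big]\le C\log n.\tag{1.3}$$
*If $d\ge3$, the expectation in (1.3) is bounded.*

On a general graph, the *level set heuristic* of [GLPP] predicts the position of the interface. Let $g$ be the voltage created by a unit current entering through $\mu_B$ and leaving through $\mu_R$. Choose a set $A^*$ of $k$ sites and a number $a$ such that $g\ge a$ on $A^*$ and $g\le a$ outside $A^*$. The prediction is that $A$ is close to $A^*$. We prove a quantitative form of it with no assumption on the graph. Let $\mathsf R$ be the largest effective resistance between two sites, and set
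$$D(A)=\sum_{z\in A\triangle A^*}|g(z)-a|.$$

**Theorem 1.3.** *For every finite connected graph, all sources and every $k$,*
$$E_\pi[D(A)]\le \mathsf R/2.$$

On the cylinder, $D(A)$ controls the mean square of $h$. Thus (1.3) shows that this bound has the right order there.

Finally, let $U\subset\mathbb R^2$ be a bounded simply connected domain with $C^2$ boundary, and let $b\ne r$ be two boundary points. Let $\Phi$ map $U$ conformally onto the upper half-plane, with $\Phi(b)=0$ and $\Phi(r)=\infty$. For $\alpha\in(0,1)$, let $U_\alpha$ be the set of the form $\{|\Phi|<t\}$ whose area is $\alpha|U|$. It is cut off by a hyperbolic geodesic $\gamma_\alpha$.

Consider the graph made of the corners and sides of the closed squares of $n^{-1}\mathbb Z^2$ contained in $U$. Take for sources point masses at boundary vertices $b_n\to b$ and $r_n\to r$, and assume $k/|V|\to\alpha$.

**Theorem 1.4.** *Let $\varepsilon>0$. With $\pi$-probability at least $1-C_\varepsilon(\log n)^2/n$, every site at distance at least $\varepsilon$ from $\gamma_\alpha$ is blue if it lies in $U_\alpha$, and red otherwise.*

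This is the conformal invariance predicted by Propp. Ganguly and Peres [GP] proved a version in which each source is spread over a small disc, whose radius tends to 0 after the mesh, and in which a vanishing fraction of the sites may have the wrong color.

Two questions remain. For $d\ge3$ we expect errors of order $\sqrt{\log n}$, which we do not prove. In curved domains, our logarithmic control is only the averaged one of Theorem 1.3.

### On previous bounds

The logarithmic bounds for internal DLA rest on one of two tools. The first is the abelian property [DF], which allows [AG1, AG2] to release explorers in waves. The second is the martingale obtained by summing a harmonic function over the cluster [JLS1]. Neither is available here. Blue and red steps do not commute, and a function which is harmonic along the paths of both explorers is constant.

The arguments of [GLPP, GP] use instead the quantity $\sum_{z\in A}g(z)$, whose drift is expressed through effective resistances. This locates the interface on the macroscopic scale.

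### On logarithmic fluctuations

Our proof has four ingredients.

(i) We measure $\mathbf 1_A-\mathbf 1_{A^*}$ in the norm dual to the Dirichlet energy. This norm is classical for the Stefan problem [Br]. Its square has an exact drift, which gives Theorem 1.3.

(ii) As in [AG1], we work on an intermediate scale, and as in [JLS1], we test against Poisson kernels. Blue explorers see the interface below its true height, and red explorers see it above. The gap between these two apparent heights bounds the error in a linearized equation, and the gap is itself the drift of an observable. Adding this observable cancels the error.

(iii) Suppose that the errors are at most $m$, and that heights averaged on a scale of order $m$ are at most $m/5$. Then the extreme levels are eroded at a positive speed, and $m$ can be replaced by $3m/4$. We iterate down to $m$ of order $\log n$.

(iv) For the lower bound, the noise builds a multiplicative chaos in the sense of Kahane [Ka]. The linearization error could be of order one on each scale, like the noise. However, it is a singular integral of a bounded function. It therefore has exponential tails, and cannot cancel all the high points of the noise.

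### Outline of the paper

Section 2 contains notation and standard estimates. In Section 3 we prove Theorem 1.3 and draw its first consequences. Section 4 proves Theorem 1.2, using three potential theory estimates which are established in Section 5. Theorem 1.4 is proved in the Appendix.

## 2. Notation and useful tools

### 2.1. Notation

We write $\langle f,\varphi\rangle=\sum_z f(z)\varphi(z)$ and
$$\mathcal Lf(z)=\sum_{z'\sim z}\big(f(z)-f(z')\big),\qquad \mathcal E(f)=\langle f,\mathcal Lf\rangle.$$
Thus $\mathcal Lg=\mu_B-\mu_R$. When $f$ has sum zero, set
$$\|f\|^2=\langle f,\mathcal L^{-1}f\rangle=\sup\{\langle f,\varphi\rangle^2:\mathcal E(\varphi)\le1\}.$$
The effective resistance is $\mathsf R(z,z')=\|\delta_z-\delta_{z'}\|^2$.

The symbols $\mathbb P,\mathbb E$ refer to one round started from a fixed configuration $A$. The stationary chain is $(A_t)_{t\in\mathbb Z}$, with law $P$. The sites converted between times $t$ and $t+1$ are $X_t$ and $Y_t$, and $E_t$ is the conditional expectation given the past at time $t$.

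On the cylinder we write $z=(\bar z,y(z))$ and $\omega(A)=\delta_I\vee\delta_O$. We also set
$$\sigma(x)=\sum_y y\,\big(\mathbf 1_A(x,y)-\mathbf 1_{\{y\le0\}}\big).$$
If $\omega(A)\le m$, then $|h|\le m$ and $0\le\sigma\le m^2$.

Constants $c,C$, and those implicit in $O(\cdot)$, depend only on $d$ and $\kappa$ unless indicated otherwise. We always assume $n$ large.

### 2.2. Some useful tools

Let a walk start with law $\mu$ and stop when it leaves a set, at a site of law $\nu$. Let $u(z)$ be its expected number of visits to $z$ before it stops, divided by the degree of $z$. We call $u$ its Green function. Counting arrivals and departures gives
$$\mathcal Lu=\mu-\nu.\tag{2.1}$$

On the cylinder, standard estimates [LP] give
$$\mathsf R\le C\log n\ \ (d=2),\qquad \mathsf R\le C\ \ (d\ge3).\tag{2.2}$$
We also have the Poincaré inequality $\sum\varphi^2\le Cn^2\mathcal E(\varphi)$ for $\varphi$ of sum zero.

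For an integer $j\ge0$, let $q_j(x)$ be the probability that the walk on $\mathbb T\times\mathbb Z$, started at $(x,j)$, first hits level 0 at $(0,0)$. Extend $q_j$ to real $j\ge 0$ by linear interpolation, and put $\dot q_j=q_{j+1}-q_j$. Each $q_j$ is a symmetric probability on $\mathbb T$. We have $q_{i+j}=q_i*q_j$ when $i$ is an integer, and $(x,y)\mapsto q_{j+y}(x)$ is harmonic wherever $j+y\ge1$.

Lift $q$ to $\mathbb Z^d$, and apply Harnack's inequality and the difference estimates for harmonic functions [LL, Section 6.3]. For $j\ge4$, $|s|\le j/2$ and $x\sim x'$, we obtain
$$c\,q_j\le q_{j+s}\le Cq_j,\qquad q_j\le C(j\wedge n)^{1-d},\tag{2.3}$$
$$|q_{j+s}-q_j|\le C\frac{|s|}{j}q_j,\qquad |q_j(x)-q_j(x')|\le\frac Cj q_j(x),\tag{2.4}$$
$$|\dot q_{j+s}-\dot q_j|\le C\frac{|s|}{j^2}q_j,\qquad |\dot q_j(x)-\dot q_j(x')|\le\frac C{j^2}q_j(x),\tag{2.5}$$
$$|q_{j+s}-q_j-s\dot q_j|\le C\frac{|s|(1+|s|)}{j^2}q_j.\tag{2.6}$$
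When $d=2$ and $1\le j\le n$, periodizing the Poisson kernel of the half-plane [LL, Section 8.1] gives
$$\frac{cj}{j^2+|x|^2}\le q_j(x)\le\frac{Cj}{j^2+|x|^2},\tag{2.7}$$
where $|x|$ is the distance to 0 in $\mathbb T$.

Finally, we recall Freedman's inequality [Fr]. If a martingale $M$ starts at 0, has increments bounded by $\beta$, and has total conditional variance at most $v$, then
$$P(|M|\ge\lambda)\le2\exp\Big(-\frac{\lambda^2}{2v+2\beta\lambda}\Big).\tag{2.8}$$

## 3. The energy of a configuration

### 3.1. Proof of Theorem 1.3

Let $f=\mathbf 1_A-\mathbf 1_{A^*}$, which has sum zero. After one round it becomes $f'=f+\delta_X-\delta_Y$, so that
$$\|f'\|^2-\|f\|^2=2\langle\mathcal L^{-1}f,\delta_X-\delta_Y\rangle+\mathsf R(X,Y).$$
Let $u$ be the Green function of the blue explorer, and let $v$ be that of the red explorer, averaged over $X$. Both are nonnegative. The function $u$ vanishes outside $A$, and $v$ vanishes on $A$. By (2.1),
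$$\mathbb E[\delta_X-\delta_Y]=\mathcal L(g-u+v).$$
Moreover, $\langle f,g\rangle=\langle f,g-a\rangle=-D(A)$. We obtain the identity
$$\mathbb E\|f'\|^2-\|f\|^2=\mathbb E\,\mathsf R(X,Y)-2\Big(D(A)+\sum_{A\setminus A^*}u+\sum_{A^*\setminus A}v\Big).$$
In particular,
$$\mathbb E\|f'\|^2-\|f\|^2\le\mathsf R-2D(A).\tag{3.1}$$
The left-hand side has mean zero under $\pi$, and the theorem follows. $\square$

### 3.2. Absence of isolated sites of the wrong color

The next statement also holds on every graph. It is used for Theorem 1.4.

**Proposition 3.1.** *Let $s>0$ and $\Lambda\ge1$. Assume that every path from the support of $\mu_B$ to $\{g<a-2s\}$ visits at least $\Lambda$ distinct sites of $\{a-2s\le g\le a-s\}$. Then*
$$\pi\big(\exists z\in A:\ g(z)\le a-3s\big)\le\frac{\mathsf R^2}{2s^2\Lambda}.$$
*The same holds with the colors exchanged and $g-a$ replaced by $a-g$.*

*Proof.* If $g(X)<a-2s$, the blue explorer has crossed $\Lambda$ blue sites at which $g\le a-s$. Hence $D(A)\ge s\Lambda$. By Theorem 1.3, this has stationary probability at most $\mathsf R/(2s\Lambda)$. The expected number of blue sites in $\{g<a-2s\}$ does not change during a stationary round. Therefore
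$$P\big(g(Y_0)<a-2s\big)=P\big(g(X_0)<a-2s\big)\le\frac{\mathsf R}{2s\Lambda}.\tag{3.2}$$

Now suppose that $z\in A$ and $g(z)\le a-3s$. Let $\varphi(z')$ be the probability that a walk from $z'$ hits $z$ before the set $B=\{g\ge a-2s\}$. Then $\mathcal L\varphi=\mathcal C(\delta_z-\nu)$, where $\nu$ is a probability on $B$, and $\mathcal C\ge1/\mathsf R$ is the conductance between $z$ and $B$. Thus
$$\langle\mu_R,\varphi\rangle\ge-\langle\mathcal Lg,\varphi\rangle=\mathcal C\big(\langle\nu,g\rangle-g(z)\big)\ge s/\mathsf R.$$
If the red walk hits $z$ before $B$, the red explorer stops outside $B$. So $\mathbb P(g(Y)<a-2s)\ge s/\mathsf R$ for every such $A$, and (3.2) gives the claim.

The proof for the other color is the same, since the sites crossed by the red explorer are red in $A$. $\square$

### 3.3. Macroscopic averages on the cylinder

On the cylinder we take $g=-y/N$ and $a=-1/N$. The set $A^*$ consists of the levels $y\le0$ and part of level 1.

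Let $e(x)$ be the number of sites of $A\triangle A^*$ in column $x$. The sum of $|y-1|$ over these sites is at least $(e(x)^2-1)/4$. Hence
$$\frac1N\sum_xe(x)^2\le4D(A)+1.\tag{3.3}$$
Since $|h|\le e+1$, Theorem 1.3 and (2.2) give the upper bound in (1.3), as well as the last assertion of Theorem 1.2.

We also need a bound that holds with high probability.

**Lemma 3.2.** *For $\varepsilon,p>0$ there is $C_{\varepsilon,p}$ such that, with $\pi$-probability at least $1-n^{-p}$,*
$$|q_j*h(x)|\le C_{\varepsilon,p}\log n\qquad\text{for all }j\ge\varepsilon n\text{ and }x\in\mathbb T.$$

*Proof.* Let $\varphi$ have sum zero and satisfy $\mathcal E(\varphi)\le1$. In each column,
$$\max_y\varphi(x,y)^2\le\frac2n\sum_y\varphi(x,y)^2+2n\sum_y\big(\varphi(x,y+1)-\varphi(x,y)\big)^2.$$
By the Poincaré inequality, $\sum_x\max_y\varphi(x,y)^2\le Cn$. Since $|\langle f,\varphi\rangle|\le\sum_xe(x)\max_y|\varphi(x,y)|$, the bound (3.3) gives
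$$\|f\|^2\le\Theta\,(2D(A)+1),\qquad\text{where }\Theta=CnN.$$
With $R=\mathsf R+1$, (3.1) becomes $\mathbb E\|f'\|^2-\|f\|^2\le R-\|f\|^2/\Theta$.

We conclude by a drift argument as in [Ha]. Let $\lambda\ge1$, $\varrho^2=8\lambda R\Theta\log n$ and $\theta=\varrho/(8R\Theta)$. Then $\theta\varrho=\lambda\log n$, and $\theta\sqrt R\le1$ for $n$ large. The increment $\|f'\|-\|f\|$ is at most $\sqrt R$ in absolute value. When $\|f\|\ge\varrho$, its mean is at most
$$\frac{R-\|f\|^2/\Theta}{2\|f\|}\le-\frac{\varrho}{4\Theta}.$$
Using $e^w\le1+w+w^2$ for $|w|\le1$, we get in that case
$$\mathbb E\,e^{\theta\|f'\|}\le\Big(1-\frac{\theta\varrho}{8\Theta}\Big)e^{\theta\|f\|}.$$
When $\|f\|<\varrho$, the left-hand side is at most $e^{\theta\varrho+1}$. Stationarity therefore gives
$$\frac{\theta\varrho}{8\Theta}\,E_\pi\big[e^{\theta\|f\|};\ \|f\|\ge\varrho\big]\le e^{\theta\varrho+1},$$
so that $\pi(\|f\|\ge2\varrho)\le Cn^{d-\lambda}$. Take $\lambda=p+d+1$.

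For $j\ge\varepsilon n$, the function $\varphi(x',y)=q_j(x'-x)$ satisfies $\mathcal E(\varphi)\le C_\varepsilon/(nN)$, by (2.3) and (2.4). The heights of $A^*$ are 0 or 1. Hence, when $\|f\|<2\varrho$,
$$|q_j*h(x)|\le1+|\langle f,\varphi\rangle|\le1+C_\varepsilon\sqrt{\lambda R\log n}.$$
We conclude with (2.2). $\square$

## 4. Fluctuations

### 4.1. The linearized motion

For a configuration $A$, define $h_j=q_j*h$ and
$$\phi^B_j(x)=N\,\mathbb E\big[q_j(\bar X-x)\big],\qquad W^B_j(x)=N\,\mathbb E\big[y(X)\,q_j(\bar X-x)\big].$$
Define $\phi^R_j$ and $W^R_j$ in the same way, with $Y$ in place of $X$. The functions $W^B_j$ and $W^R_j$ are the heights of the interface as seen by the two explorers. Set
$$\Gamma_j=W^R_j-W^B_j,\qquad \xi_j=W^B_j+W^R_j-2h_j.$$
Each of these functions is the convolution of $q_j$ with a function that does not depend on $j$. A dot means that $q_j$ is replaced by $\dot q_j$.

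The following two propositions are proved in Section 5.

**Proposition 4.1.** *There is a constant $C_0$ with the following property. Let $m\ge1$ be an integer, and assume $\omega(A)\le m$ and $30m\le j\le\kappa n/4$. Then, uniformly on $\mathbb T$,*
$$\phi^B_j=1+O(m/j),\qquad\phi^R_j=1+O(m/j),\tag{4.1}$$
$$\phi^B_j-\phi^R_j=2\dot h_j+\dot\xi_j+O(m^2/j^2+m/n),\tag{4.2}$$
$$|\xi_j|\le\Gamma_j+2+Cm^2/j,\tag{4.3}$$
$$|\dot\xi_j|\le\frac{C_0}{j}\big(\Gamma_j+2+Cm^2/j\big).\tag{4.4}$$
*The second estimate in (4.1) also holds conditionally on $X$.*

For the second proposition, let $M_s(A)$ denote either the number of blue sites with $y>s$, or the number of red sites with $1-y>s$. In both cases put $\rho_s=(M_{s-1}-M_s)/N$. This is the density of that color in a single level.

**Proposition 4.2.** *For each integer $K\ge30$ there is $c_K\in(0,1)$ with the following property. Let $30\le m\le n$ be an integer, and assume $\omega(A)\le m$ and $\max|h_{Km}|\le m/5$. Then, for both choices of $M_s$ and all integers $s\ge m/2$,*
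$$\mathbb E[M_s(A')-M_s(A)]\le(1-c_K)\rho_s-\rho_{s+1}.\tag{4.5}$$

We now follow the interface through a kernel that narrows as time passes. Fix $x\in\mathbb T$, a final time $T$ and a final scale $j_0$. For $t\le T$, set
$$j(t)=j_0+\frac{2(T-t)}N,\qquad S_t=q_{j(t)}*h(t)\,(x),\qquad S'_t=\frac{q_{j(t)}*\sigma(t)\,(x)}{j(t)},$$
where $h(t)$ and $\sigma(t)$ refer to $A_t$. Writing $j=j(t+1)$, we have
$$S_{t+1}-S_t=(q_j-q_{j+2/N})*h(t)\,(x)+q_j(\bar X_t-x)-q_j(\bar Y_t-x).$$
Suppose that $\omega(A_t)\le m$ and $30m\le j\le\kappa n/4$. By (2.6), the first term on the right is $-\frac2N\dot h_j+O(m/(Nj^2))$. Thus (4.2) gives
$$N\,E_t[S_{t+1}-S_t]=\dot\xi_j(t,x)+O(m^2/j^2+m/n).\tag{4.6}$$
Similarly, (2.4) and the bound $0\le\sigma\le m^2$ give
$$N\,E_t[S'_{t+1}-S'_t]=-\Gamma_j(t,x)/j+O(m^2/j^2).\tag{4.7}$$

### 4.2. Bounding averaged heights

**Lemma 4.3.** *There is an integer $K\ge30$ with the following property. For every $p>0$ there is $C_1$ such that, for all integers $m\in[C_1\log n,n]$ and all $T$,*
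$$P\Big(\omega(A_t)\le m\text{ for all }t\in[T-nN,T],\ \ \max_x|h_{Km}(T,x)|>m/5\Big)\le n^{-p}.$$

*Proof.* The integer $K$ and a number $\varepsilon\le\min(1,\kappa/12)$ are chosen below. If $Km\ge\varepsilon n$, the claim follows from Lemma 3.2.

Assume $Km<\varepsilon n$. Take $j_0=Km$ and $L=\lceil\varepsilon nN/2\rceil$, so that $\varepsilon n\le j(T-L)\le3\varepsilon n$. For either sign, consider the process $\pm S_t+C_0S'_t$ on $[T-L,T]$. By (4.4), (4.6) and (4.7), the terms in $\Gamma_j$ cancel. When $\omega(A_t)\le m$, the drift is therefore at most
$$\frac CN\Big(\frac1j+\frac{m^2}{j^2}+\frac mn\Big),\qquad j=j(t+1).$$
The sum of these bounds over $t\in[T-L,T)$ is at most $C(\log n+m/K+\varepsilon m)$.

Multiply the martingale increments of this process by $\mathbf 1\{\omega(A_t)\le m\}$. They are then bounded by $C$. By (2.3) and (4.1), their conditional variances are at most
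$$\frac CN\,(\max q_j)\,(\phi_j^B+\phi_j^R)\le\frac C{Nj}.$$
The total variance is at most $C\log n$. By (2.8) and a union bound over $x$ and the sign, all these martingales are at most $C_p\log n$, outside an event of probability $n^{-p}/2$.

Lemma 3.2 gives $|S_{T-L}|\le C_{\varepsilon,p}\log n$ for all $x$, outside another event of probability $n^{-p}/2$. Moreover, when $\omega(A_{T-L})\le m$,
$$S'_{T-L}\le\frac{m^2}{\varepsilon n}\le\frac mK,$$
and we always have $S'_T\ge0$.

Outside the two exceptional events, the assumption $\omega\le m$ on $[T-L,T]$ thus implies
$$\max_x|h_{Km}(T,x)|\le C\Big(\frac1K+\varepsilon\Big)m+C_{\varepsilon,p}\log n.$$
Here $C$ does not depend on $K$, $\varepsilon$ or $p$. Choose $K$ and $\varepsilon$ so that $C(1/K+\varepsilon)\le1/10$, and then take $C_1=10C_{\varepsilon,p}$. $\square$

From now on $K$ is fixed, and constants may depend on it.

### 4.3. Bounding inner and outer fluctuations

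We prove (1.1). Let $m\in[C_1\log n,n]$ be an integer, $s_0=\lceil m/2\rceil$ and $\beta=(1-c_K/2)^{-1}$. For either choice of $M_s$, set
$$Q(A)=\sum_{s\ge s_0}\beta^{s-s_0}M_s(A).$$
Since $M_s=N\sum_{s'>s}\rho_{s'}$, we have
$$Q\le\frac N{\beta-1}\sum_{s>s_0}\beta^{s-s_0}\rho_s.$$
Suppose that $A$ satisfies the assumptions of Proposition 4.2. Summing (4.5) gives
$$\mathbb E[Q(A')-Q(A)]\le\rho_{s_0}-\frac{c_K}2\sum_{s>s_0}\beta^{s-s_0}\rho_s\le1-\frac cNQ(A).$$
For such $A$ we also have $Q(A)\le CN\beta^m$.

Let $L'=C_2mN$, with $C_2$ a large integer. Let $\mathcal H$ be the event that $A_t$ satisfies the assumptions of Proposition 4.2 for all $t\in[T-L',T)$. Iterating the last inequality, we get
$$E[Q(A_T);\mathcal H]\le(1-c/N)^{L'}CN\beta^m+N/c\le CN.$$
If the corresponding error, $\delta_O$ or $\delta_I$, exceeds $3m/4$, then $Q\ge\beta^{m/4-2}$. Hence
$$P\big(\mathcal H,\ \omega(A_T)>3m/4\big)\le CN\beta^{-m/4}.$$

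We combine this with Lemma 4.3, applied at each time in $[T-L',T)$. Put $C_3=C_2+1$. For every $p'$, if $C_1$ is large enough, then for all integers $m\in[C_1\log n,n]$ and all $T$,
$$P\Big(\omega(A_t)\le m\text{ for all }t\in[T-C_3nN,T],\ \ \omega(A_T)>3m/4\Big)\le n^{-p'}.\tag{4.8}$$

Take $p'=p+d+3$. With probability at least $1-n^{-p}$, none of the events in (4.8) occurs with $0\le T\le n^{d+1}$. Assume this, and let $m_0=n$ and $m_{i+1}=\lfloor3m_i/4\rfloor$. We always have $\omega\le m_0$. By induction, as long as $m_{i-1}\ge C_1\log n$,
$$\omega(A_t)\le m_i\qquad\text{for all }t\in[iC_3nN,\,n^{d+1}].$$
After $O(\log n)$ steps we reach $m_i<C_1\log n$, and the time interval still contains $n^{d+1}$. By stationarity, (1.1) follows. $\square$

### 4.4. Lower bound for the deviations

We now assume $d=2$, so that $N=n$. By (1.1), we can fix an integer $m=O(\log n)$, with $m\ge\log n$, such that $\pi(\omega>m)\le n^{-10}$. Let
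$$\ell=\lfloor n^{1/8}\rfloor,\qquad j_0=\lfloor n^{1/4}\rfloor,\qquad I=\lfloor n^{1/2}\rfloor,\qquad L=In,\qquad j_1=j_0+2I.$$
We use the process $S_t$ with $T=0$, on the time interval $[-L,0]$. Note that $j(-L)=j_1$.

With $j=j(t+1)$, let $\Delta_t(x)$ be the variable $q_j(\bar X_t-x)-q_j(\bar Y_t-x)$, centered under $E_t$ and then multiplied by $\mathbf 1\{\omega(A_t)\le m\}$. Put
$$M(x)=\sum_{t=-L}^{-1}\Delta_t(x).$$

**Step 1: the noise.** We claim that, when $\omega(A_t)\le m$,
$$E_t[\Delta_t(x)^2]\ge\frac c{nj},\qquad E_t|\Delta_t(x)\Delta_t(x')|\le C\Big(\frac{q_j(x-x')}n+\frac1{n^2}\Big).\tag{4.9}$$

By (2.7), for a large constant $K'$ we have $q_j\le\frac12q_{K'j}+Cjq_j^2$. Indeed, the first term suffices for $|x|\ge K'j$, and the second suffices elsewhere. Evaluate this inequality at $\bar Y_t-x$ and use (4.1) conditionally on $X_t$. The conditional second moment of $q_j(\bar Y_t-x)$ is then at least $c/(nj)$, while its conditional mean is $O(1/n)$. This proves the first bound.

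For the second bound, (2.7) gives
$$q_j(w-x)\,q_j(w-x')\le Cq_j(x-x')\big(q_j(w-x)+q_j(w-x')\big).$$
With (4.1), this controls the products that involve the same explorer twice. The other products contribute $O(1/n^2)$, again by (4.1).

**Step 2: the drift.** We construct a random function $\eta$ on $\mathbb T$ and an event $\mathcal G$, with $P(\mathcal G^c)=O(n^{-8})$, such that on $\mathcal G$
$$\big|h_{j_0}(0,x)-h_{j_1}(-L,x)-M(x)-\eta(x)\big|\le1\qquad\text{for all }x,\tag{4.10}$$
and such that, for some constant $\gamma_0>0$,
$$E\Big[\frac1n\sum_xe^{\gamma_0|\eta(x)|}\Big]\le C.\tag{4.11}$$

For $i\in\mathbb Z$, define the time averages
$$\zeta(i,x)=\frac1n\sum_{in\le t<(i+1)n}\xi_\ell(t,x),\qquad\bar\zeta(i,x)=\frac1\ell\sum_{i'=i}^{i+\ell-1}\zeta(i',x).$$
Let $\mathcal G$ be the event that $\omega(A_t)\le m$ for all $|t|\le n^2$, and that $|\bar\zeta(i,x)|\le3$ for all $x$ and all $-I\le i\le-1$.

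To estimate $P(\mathcal G^c)$, note that the drift of $q_\ell*\sigma(t)\,(x)$ is exactly $-\Gamma_\ell(t,x)/n$. When $\omega(A_t)\le m$, its martingale increments are $O(m/\ell)$, with conditional variance $O(m^2/(\ell n))$. By (2.8), over $\ell n$ rounds the martingale formed by these increments is at most $m^2$ in absolute value, except with probability $2e^{-cm^2}$. Since $0\le\sigma\le m^2$, the average of $\Gamma_\ell(t,x)$ over these rounds is then at most $2m^2/\ell$. By (4.3), this gives $|\bar\zeta|\le2+Cm^2/\ell\le3$. A union bound yields $P(\mathcal G^c)=O(n^{-8})$.

On $\mathcal G$, we sum (4.6) and use $\dot\xi_j=\dot q_{j-\ell}*\xi_\ell$. The error terms add up to $O(m^2/j_0+mI/n)=o(1)$, so that
$$h_{j_0}(0,\cdot)-h_{j_1}(-L,\cdot)-M=\frac1n\sum_{t=-L}^{-1}\dot q_{j(t+1)-\ell}*\xi_\ell(t)+o(1).$$
Put $\chi_i=\dot q_{j_0-\ell+2i}$ for $1\le i\le I$, and $\chi_i=0$ otherwise. By (2.4) and (2.5),
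$$\sum_{i\in\mathbb Z}\|\chi_{i+1}-\chi_i\|_{\ell^1}\le C/j_0.$$
On $\mathcal G$ we have $|\xi_\ell|\le Cm$, by (4.1). By (2.5), freezing the kernel during each block of $n$ rounds therefore costs $O(m/j_0)$. Replacing $\zeta$ by $\bar\zeta$ then costs $O(m\ell/j_0)$. Both errors are $o(1)$.

Let $\zeta^*$ be $\bar\zeta$ truncated to $[-3,3]$, and define
$$\eta(i,\cdot)=\sum_{i'}\chi_{i'}*\zeta^*(i-i',\cdot),\qquad \eta=\eta(0,\cdot).$$
We have proved (4.10).

By Lemma 5.2 below, convolution with $\chi$ has norm at most $Cp$ on $\ell^p(\mathbb Z\times\mathbb T)$, for every $p\ge2$. Apply it to the restriction of $\zeta^*$ to $-I\le i<I$. This gives
$$\sum_{0\le i<I}\sum_x|\eta(i,x)|^p\le(3Cp)^p\,2In.$$
The law of $\eta(i,\cdot)$ does not depend on $i$, by stationarity. Hence $E[\frac1n\sum_x|\eta(x)|^p]\le2(3Cp)^p$, and (4.11) follows by expanding the exponential.

**Step 3: the high points of the noise.** For a small constant $\gamma\in(0,\gamma_0\wedge1]$, set
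$$\mathcal M(x)=\prod_{t=-L}^{-1}\frac{e^{\gamma\Delta_t(x)}}{E_t\,e^{\gamma\Delta_t(x)}}.$$
Then $E_{-L}\,\mathcal M(x)=1$. The variables $\Delta_t(x)$ are centered and bounded by 1. Thus each denominator is at least $\exp(c\gamma^2E_t[\Delta_t(x)^2])$. Since $\log(j_1/j_0)\ge\frac14\log n$, the first bound in (4.9) gives, on $\mathcal G$,
$$\mathcal M(x)\le n^{-c\gamma^2}e^{\gamma M(x)}.\tag{4.12}$$

Next, the conditional covariance of $e^{\gamma\Delta_t(x)}$ and $e^{\gamma\Delta_t(x')}$ is at most $C\gamma^2E_t|\Delta_t(x)\Delta_t(x')|$. By the second bound in (4.9) and successive conditioning,
$$E_{-L}[\mathcal M(x)\mathcal M(x')]\le\exp\Big(C\gamma^2\Big[n^{-1/2}+\sum_{j=j_0}^{j_1}\frac j{j^2+|x-x'|^2}\Big]\Big).$$
The right-hand side is always at most $n^{C\gamma^2}$, and it is $1+O(n^{-1/2})$ when $|x-x'|\ge n^{3/4}$. Fix $\gamma$ so small that $C\gamma^2\le1/8$. For every set $G\subset\mathbb T$ determined by the past at time $-L$, the conditional variance of $\frac1n\sum_{x\in G}\mathcal M(x)$ is then $O(n^{-1/8})$.

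**Step 4: conclusion.** Take
$$G=\{x:\ h_{j_1}(-L,x)\ge-(\log n)^{3/4}\}.$$
Convolution with $q_{j_1}$ contracts $\ell^2(\mathbb T)$. The upper bound in (1.3) therefore shows that $|G|/n\to1$ in probability. By Step 3 and (4.11), with probability tending to 1, the event $\mathcal G$ holds and
$$\frac1n\sum_{x\in G}\mathcal M(x)\ge\frac12,\qquad\frac1n\sum_xe^{\gamma|\eta(x)|}\le\log n.$$
For $x\in G$, (4.10) gives
$$M(x)\le\delta_O(A_0)+(\log n)^{3/4}+|\eta(x)|+1.$$
Inserting this in (4.12), we obtain
$$\tfrac12\,n^{c\gamma^2}\le(\log n)\,\exp\Big(\gamma\big[\delta_O(A_0)+(\log n)^{3/4}+1\big]\Big).$$
Thus $\delta_O(A_0)\ge\frac12c\gamma\log n$ for $n$ large. The same argument with $-\Delta_t$, $-h$ and $-\eta$ bounds $\delta_I$ from below. This proves (1.2).

Finally, (4.9) gives $E[M(x)^2]\ge c\log n$. The contribution of $\mathcal G^c$ to this expectation is $o(1)$, because $|M|\le L$. By (4.10), (4.11) and stationarity,
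$$c\log n\le C\Big(1+E_\pi\Big[\frac1n\sum_xh(x)^2\Big]\Big).$$
This is the lower bound in (1.3), and the proof of Theorem 1.2 is complete. $\square$

## 5. Potential theory estimates

Let $y_0=1-H$ be the bottom level. Continue the walk of the blue explorer after it stops, and let $Z_s$ be its position when it first visits level $s$. We use two elementary facts.

- By rotation invariance, $Z_s$ is uniform on level $s$.
- If $y(X)>s$, then the explorer visits $Z_s$ before it stops. In particular, $Z_s\in A$.

The proofs below for the blue explorer do not use the value of $|A|$. They use only that both ends of the cylinder are at distance at least $\kappa n/2$ from level 0. They therefore apply to the red explorer after a reflection.

### 5.1. Proof of Proposition 4.1

**Lemma 5.1.** *Let $m\ge1$ be an integer. Assume $\{y\le-m\}\subset A\subset\{y\le m\}$ and $4m\le j\le\kappa n/4$. Then*
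$$\phi^B_j=1+O(m/j),\tag{5.1}$$
$$\phi^B_j=1+\dot W^B_j+O(m^2/j^2+m/n),\tag{5.2}$$
$$W^B_j\le h_j+1+Cm^2/j.\tag{5.3}$$

*Proof.* We may work at the point $x=0$. Note that $-m<y(X)\le m+1$.

Let $F(x',y)=q_{j-y}(x')$ for $y\le m+1$, extended arbitrarily above. Then $\mathcal LF=0$ on the levels $y_0<y\le m$. On the bottom level, $\mathcal LF(x',y_0)=\dot q_{j-y_0}(x')$. This function has sum zero, and it is $O(1/(nN))$ by (2.3) and (2.4).

Let $u$ be the Green function of the blue explorer. For the set $\{y\le s\}$, the Green function is $(s+1-y)/N$. Monotonicity in the domain therefore gives $|Nu-H|\le m$ on the bottom level. By (2.1),
$$N\,\mathbb E F(X)=1-N\langle u,\mathcal LF\rangle=1+O(m/n).$$
By (2.4) and (2.6),
$$F(X)=q_j(\bar X)\big(1+O(m/j)\big),$$
$$F(X)=q_j(\bar X)-y(X)\,\dot q_j(\bar X)+O(m^2/j^2)\,q_j(\bar X).$$
The first expansion gives (5.1), and the second then gives (5.2).

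Now start the explorer from a site $z\in A$ with $y(z)\ge-m$. By monotonicity and the symmetry of Green's function, its Green function has sum at most $2m+1$ on the bottom level. Hence
$$\mathbb E_zF(X)\le F(z)+\frac{Cm}{nN}.$$
For $-m\le s\le m$, apply the strong Markov property when the walk first visits level $s$. Since $F\ge0$, the two facts above give
$$N\,\mathbb E\big[F(X);\ y(X)>s\big]\le\sum_{z\in A,\ y(z)=s}F(z)+\frac{Cm}n.$$
Summing over $s$, we get
$$N\,\mathbb E\big[(y(X)+m)F(X)\big]\le\sum_{z\in A,\ y(z)\ge-m}F(z)+\frac{Cm^2}n.$$
Replace $F$ by $q_j(1+O(m/j))$ on both sides. By (5.1), the left-hand side is $W^B_j+m+O(m^2/j)$. Column $x'$ contains $h(x')+m+1$ blue sites with $y\ge-m$, so the right-hand side is $h_j+m+1+O(m^2/j)$. This proves (5.3). $\square$

We now prove the proposition. Condition on $X$, and reflect the complement of $A\cup\{X\}$ by $y\mapsto-y$. The reflected set satisfies the assumption of Lemma 5.1 with $m+2\le3m$ in place of $m$, and its height function is at most $-h-1$. Hence, for $12m\le j\le\kappa n/4$, we have $\phi^R_j=1+O(m/j)$ conditionally on $X$. Averaging over $X$, we also have
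$$\phi^R_j=1-\dot W^R_j+O(m^2/j^2+m/n),\qquad W^R_j\ge h_j-Cm^2/j.$$
Together with (5.1) and (5.2), this proves (4.1) and (4.2).

The two quantities
$$h_j+1+Cm^2/j-W^B_j\qquad\text{and}\qquad W^R_j-h_j+Cm^2/j$$
are nonnegative. Their sum is $\Gamma_j+1+2Cm^2/j$, and their difference is $1-\xi_j$. This proves (4.3), for all $j\ge12m$.

Finally, let $i=\lceil j/2\rceil$, so that $j-i\ge12m$. Then $\dot\xi_j=\dot q_i*\xi_{j-i}$. By (2.4) and (4.3),
$$|\dot\xi_j|\le\frac Cj\,q_i*\big(\Gamma_{j-i}+2+Cm^2/j\big).$$
Since $q_i*\Gamma_{j-i}=\Gamma_j$, this is (4.4). $\square$

### 5.2. Proof of Proposition 4.2

Let $\rho_s$ be the density of blue sites in level $s$. We first prove the following claim. If $\omega(A)\le m+1$ and $h_{Km}\le m/5$ everywhere, then
$$\mathbb P(y(X)>s)\le(1-c_K)\rho_s\qquad\text{for }s\ge m/2.\tag{5.4}$$
We may assume that $s\le m+1$ and that $s$ is below the top level, since otherwise the left-hand side vanishes.

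Fix $x\in\mathbb T$ and let $m'=\lfloor m/3\rfloor$. Column $x'$ contains at least $m'-h(x')$ red sites with $y\le m'$, and all of them have $y\ge-m$. Averaging against $q_{Km}(x'-x)$ gives at least $m'-m/5\ge m/10$ such sites, spread over at most $2m$ levels. Hence there is a level $s'=s'(x)\in[-m,m']$ such that
$$\sum_{x'}q_{Km}(x'-x)\,\mathbf 1\{(x',s')\notin A\}\ge\frac1{20}.\tag{5.5}$$

For $y\le s$, let $F(x',y)$ be the probability that a walk from $(x',y)$ first visits level $s$ at $(x,s)$. This function has sum 1 on each level. Reflecting it across the bottom of the cylinder gives a nonnegative harmonic function on a slab. The boundary of this slab is at distance at least $cn$ from level $y_0$. By Harnack's inequality, $F\ge c/N$ on level $y_0$.

On that level, (2.3) gives $q_{s-y_0}\le C/N$. The maximum principle between levels $y_0$ and $s$ then yields
$$F(x',y)\ge c\,q_{s-y}(x'-x).$$
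Since $m/6\le s-s'\le3m$, repeated use of (2.3) gives $F(x',s')\ge c'_Kq_{Km}(x'-x)$. By (5.5) and the uniformity of $Z_{s'}$,
$$\mathbb P\big(Z_{s'(x)}\notin A,\ Z_s=(x,s)\big)\ge\frac{c_K}N.$$
If $y(X)>s$ and $Z_s=(x,s)$, then both $(x,s)$ and $Z_{s'(x)}$ are blue. Summing over the blue sites $(x,s)$ of level $s$ proves (5.4).

The red walk first visits level $s+1$ at a uniform site. If that site is blue, the red explorer has stopped by then, above level $s$. Therefore
$$\mathbb P(y(Y)>s)\ge\rho_{s+1}.\tag{5.6}$$
Subtracting (5.6) from (5.4) gives (4.5) for the first choice of $M_s$.

For the second choice, exchange the colors and reflect by $y\mapsto1-y$, which changes $h$ into $-h$. The analogue of (5.6) holds for the blue explorer. Conditionally on $X$, the reflected complement of $A\cup\{X\}$ satisfies the assumptions of (5.4). Its level densities are at most those of the reflected complement of $A$. Thus (4.5) holds in this case too. $\square$

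### 5.3. A singular integral estimate

**Lemma 5.2.** *Assume $d=2$. Let $J\ge4$ and $I\ge1$ be integers with $J+2I\le n$. Put $\chi_i=\dot q_{J+2i}$ for $1\le i\le I$, and $\chi_i=0$ otherwise. For every $p\ge2$, convolution with $(i,x)\mapsto\chi_i(x)$ has norm at most $Cp$ on $\ell^p(\mathbb Z\times\mathbb T)$, where $C$ is an absolute constant.*

*Proof.* For integer $j$, the Fourier coefficient of $q_j$ at frequency $\vartheta$ is $\lambda^j$, where $\lambda\in(0,1]$ solves $\lambda+\lambda^{-1}=4-2\cos\vartheta$. The multiplier of $\chi$ is therefore bounded by
$$(1-\lambda)\sum_{i=1}^I\lambda^{J+2i}\le1.$$
So the operator has norm at most 1 on $\ell^2$.

Equip $\mathbb Z\times\mathbb T$ with the supremum distance. Counting measure is doubling, uniformly in $n$. We check Hörmander's condition: for $|w|=r\ge1$,
$$\sum_{|z|>2r}|\chi(z-w)-\chi(z)|\le C.\tag{5.7}$$
Write $z=(i,x)$ and $w=(w_1,w_2)$. The terms with $i<-2r$ vanish.

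If $|i|\le2r$, then $|x|>2r$. By (2.4) and (2.7), $\sum_{|x|>r}|\dot q_j(x)|\le C/r$. These terms therefore contribute at most
$$2\sum_{1\le i\le3r}\ \sum_{|x|>r}|\chi_i(x)|\le C.$$

If $i>2r$ and both $i$ and $i-w_1$ are at most $I$, then (2.5) bounds the sum over $x$ by $Cr/i^2$. The sum of these bounds over $i>2r$ is at most $C$.

Finally, there are at most $r$ values of $i>2r$ for which exactly one of $i$ and $i-w_1$ exceeds $I$. Each contributes at most $C/r$, by (2.4). This proves (5.7).

We now use the Calderón–Zygmund theorem on doubling spaces [CW, Chapter III]. It states that an $L^2$-bounded operator whose kernel satisfies (5.7) is of weak type $(1,1)$, with a constant depending only on these two bounds and on the doubling constant. It applies both to our operator and to its adjoint. Marcinkiewicz interpolation and duality then give the bound $Cp$ for $p\ge2$. $\square$

## Appendix: Proof of Theorem 1.4

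Write $g_n$ and $a_n$ for the voltage and the level of Theorem 1.3. We verify the assumption of Proposition 3.1.

Since $\partial U$ is $C^2$, for $n$ large the union $U_n$ of the squares is simply connected, and near its boundary it is locally the region below a Lipschitz staircase. Two standard consequences follow.

- Each vertex is within $O(1+\delta n)$ steps of the set of vertices at distance at least $\delta$ from $\partial U$.
- Each vertex is within $O(1)$ steps of the apex of a lattice cone of fixed aperture and macroscopic length. Spreading a unit flow through this cone gives $\mathsf R\le C\log n$.

In this appendix, constants may depend on $U$, $b$, $r$ and $\alpha$.

**The dual function.** The points $b_n$ and $r_n$ divide $\partial U_n$ into two arcs. The current of $g_n$ has no divergence at the other vertices. By planar duality, there is a function $\psi_n$ on the squares, extended by 0 beyond one arc and by 1 beyond the other, whose difference across each edge is the current in that edge. The current is a gradient, so $\psi_n$ is harmonic. It is thus the probability that simple random walk on the squares leaves $U_n$ through the second arc.

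By the invariance principle, with the appropriate labeling of the arcs, $\psi_n$ converges locally uniformly in $U$ to $\pi^{-1}\arg\Phi$. By the difference estimates [LL, Section 6.3], its rescaled gradient converges as well. Fixing the additive constant in $g_n$, we deduce that
$$g_n\to g_\infty:=-\pi^{-1}\log|\Phi|\qquad\text{locally uniformly in }U.$$

**Control up to the boundary.** Fix $\delta>0$, and consider squares at distance at least $\delta$ from $b$ and $r$. The domain satisfies a uniform exterior disc condition. By the gambler's ruin estimate, at distance $\varrho$ from $\partial U$ the function $\psi_n$ differs from the nearby boundary value by at most $C_\delta(\varrho+1/n)$. The difference estimates then give, for edges outside the $\delta$-neighborhoods of $b$ and $r$,
$$|g_n(z)-g_n(z')|\le C_\delta/n\qquad(z\sim z').\tag{A.1}$$
Hence $g_n\to g_\infty$ uniformly outside any neighborhood of $\{b,r\}$.

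Near $b$, the function $g_n$ is superharmonic, and $g_\infty$ tends to $+\infty$. By the minimum principle, for every $M$ we have $g_n\ge M$ on a fixed neighborhood of $b$, for $n$ large. Similarly, $g_n\le-M$ on a fixed neighborhood of $r$. Since $k/|V|\to\alpha$, it follows that $a_n$ converges to the value of $g_\infty$ on $\gamma_\alpha$.

**Conclusion.** Given $\varepsilon>0$, there is therefore $s>0$ such that the following hold for $n$ large.

- At distance at least $\varepsilon$ from $\gamma_\alpha$, we have $g_n\ge a_n+3s$ in $U_\alpha$, and $g_n\le a_n-3s$ outside $U_\alpha$.
- The band $\{|g_n-a_n|\le3s\}$ avoids fixed neighborhoods of $b$ and $r$.

By (A.1), Proposition 3.1 applies to both colors with $\Lambda\ge c_\varepsilon n$. The probability that some site at distance at least $\varepsilon$ from $\gamma_\alpha$ has the wrong color is thus at most
$$\frac{\mathsf R^2}{s^2\Lambda}\le\frac{C_\varepsilon(\log n)^2}{n}.\qquad\square$$
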